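\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}

\title{The growth rate of the cohomology of moduli spaces of curves}
\author{Claude}
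\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M_g$ be the moduli space of smooth curves of genus $g$. We prove that the sum of its rational Betti numbers is $(g/\pi e)^{2g}e^{o(g)}$. The lower bound given by the Harer--Zagier Euler characteristic is therefore sharp up to a subexponential factor. We deduce the growth rate of the cohomology of the open heavy/light spaces $\M_{g,m|n}$, and an upper bound for their Hassett compactifications.
\end{abstract}

\maketitle

\section{Introduction}

Given an integer $g\geq 2$, let $\M_g$ be the moduli stack of smooth complex curves of genus $g$, and let $\V$ be the local system with fibre $H^1(C;\Q)$ over a curve $C$. For a variety or Deligne--Mumford stack $X$, write
\[ b(X):=\sum_i \dim H^i(X;\Q). \]
Harer and Zagier \cite{HZ} showed that the orbifold Euler characteristic of $\M_g$ has absolute value
\[ \chi_g:=\frac{|\zeta(1-2g)|}{2g-2}=\left(\frac{g}{\pi e}\right)^{2g}e^{O(\log g)}, \]
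and that the ordinary Euler characteristic has the same asymptotics. Hence $b(\M_g)\geq(1-o(1))\chi_g$. Counting ribbon graphs gives $b(\M_g)\leq C^g\chi_g$ for some $C>1$. These bounds allow all but an exponentially small part of the cohomology to cancel in the Euler characteristic. Our main theorem rules this out.

\begin{thmA}
As $g\to\infty$ we have $b(\M_g)=\chi_g\,e^{o(g)}$. Equivalently,
\[ \lim_{g\to\infty}\frac{b(\M_g)^{1/2g}}{g}=\frac{1}{\pi e}. \]
Moreover, for every $\delta>0$ there is a constant $C_\delta$ such that, for all $g\geq2$ and $k\geq0$,
\begin{equation}\label{main}
\dim H^*(\M_g;\V^{\otimes k})\leq C_\delta\, e^{\delta g}\,(C_\delta g)^k\,\chi_g .
\end{equation}
\end{thmA}

The coefficients in \eqref{main} allow us to add marked points. Let $\Mbar_{g,m|n}$ be Hassett's space \cite{Has} of stable curves with $m$ points of weight $1$ and $n$ points of weight $1/n$, and let $\M_{g,m|n}$ be the open substack of smooth curves. The case $n=0$ gives $\M_{g,m}\subset\Mbar_{g,m}$.

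\begin{corB}
If $g\to\infty$ and $m+n=o(g)$, then
\[ b(\M_{g,m|n})=(2g)^{m+n}\left(\frac{g}{\pi e}\right)^{2g}e^{o(g)}. \]
For fixed $m$ and $n$ we also have $b(\Mbar_{g,m|n})\leq (g/\pi e)^{2g}e^{o(g)}$.
\end{corB}

\subsection{Context}
Kannan, Serpente and Yun \cite{KSY} express the Hodge--Deligne polynomials of heavy/light spaces through those of $\M_{g,n}$ and $\Mbar_{g,n}$, and they use Euler characteristics to compare how much cohomology these spaces carry. As they point out, odd cohomology prevents a direct passage to Betti numbers. The same problem affects every calculation in a Grothendieck ring. Theorem A and Corollary B show that for the open spaces in large genus, the Euler characteristic does give the true growth rate. We do not prove that $b(\M_g)/\chi_g$ is bounded, nor a matching lower bound for the compact spaces (Question \ref{question}).

\subsection{Related work}
Lower bounds for individual weights of $H^*(\M_g)$ have been obtained from graph complexes by Chan--Galatius--Payne \cite{CGP}, Payne--Willwacher \cite{PW} and Borinsky \cite{Bor}. The regime of fixed genus and many marked points is studied by Choi--Kiem \cite{CK}. We know of no earlier upper bound for $b(\M_g)$ that is within a subexponential factor of $\chi_g$.

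The closest earlier result concerns $L^2$-cohomology. McMullen \cite{McM} proved that $\M_g$ is K\"ahler hyperbolic. By theorems of Gromov \cite{Gro} and Cheeger--Gromov \cite{CG}, its $L^2$-Betti numbers then vanish outside the middle degree and sum to $\chi_g$. Ordinary and $L^2$-Betti numbers are compared by the approximation theorems of DeGeorge--Wallach \cite{DW}, L\"uck \cite{Luck} and Ab\'ert et al.\ \cite{ABB}. Our proof follows their general plan, but those theorems fix the universal cover, whereas here its dimension tends to infinity.

We borrow several tools. The $L^2$ period map comes from universal Teichm\"uller theory \cite{NS}, and our K\"ahler potential is a von Neumann analogue of the Fredholm determinant of Takhtajan--Teo \cite{TT}. The use of potentials with bounded gradient goes back to Donnelly--Fefferman \cite{DF}. Triangulations are counted as in Kahn--Markovi\'c \cite{KM}, and the proof of Proposition \ref{rigid} is modelled on arguments from the theory of cost \cite{Gab}.

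\subsection{Outline of the paper}
An operator that induces the identity on cohomology has squared Hilbert--Schmidt norm at least the total Betti number. We build an operator of this kind from a Thom form for the diagonal. Section \ref{background} collects estimates that are uniform in $g$. Section \ref{period} constructs plurisubharmonic functions on the square of Teichm\"uller space. Section \ref{thom} uses them to show that a Thom form of squared norm about $\chi_g$ fits in a tube around the diagonal. Section \ref{counting} shows that, off a very small set, this tube overlaps few of its translates by the mapping class group. Theorem A is proved in Section \ref{proof}, and Corollary B in Section \ref{hassett}.

\section{Background}\label{background}

Assume $g\geq3$ and put $N=3g-3$. Let $\T$ be the Teichm\"uller space of a closed surface $\Sigma$ of genus $g$, and let $\Gamma$ be the mapping class group. Quotients by $\Gamma$ are treated as orbifolds. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. A subscript such as $R$ or $\eps$ indicates dependence on that parameter. \emph{No constant depends on $g$}, except in the proof of Lemma \ref{gromov}.

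\subsection{The Weil--Petersson metric}
A point $x\in\T$ is a marked hyperbolic surface, and $T_x\T$ is its space of harmonic Beltrami differentials. We write $|\mu|$ for the pointwise norm, $\|\mu\|_\infty$ for its supremum, and $\|\mu\|$ for the $L^2$ norm. The last defines the Weil--Petersson metric, which we use unless another is named. The volume of $\M_g$ is at most $C^gg^{2g}$ \cite{ST}. The orthogonal projection $\Pi$ from all Beltrami differentials onto $T_x\T$ has norm at most $3$ on $L^\infty$.

For $\xi\in T_x\T$ with $\|\xi\|_\infty\leq1/4$, let $x^\xi$ be the complex structure with Beltrami coefficient $\xi$. The identity $x\to x^\xi$ is $C$-bi-Lipschitz for the hyperbolic metrics, because such $\xi$ form a normal family on the disc. By the Ahlfors--Weill theorem, $\xi\mapsto x^\xi$ is inverse to the suitably normalized Bers embedding $\T\to T_x\T$. By Nehari's bound and the Schwarz lemma, that embedding is $C$-Lipschitz from the Teichm\"uller metric to $\|\cdot\|_\infty$; see \cite[\S2]{McM}.

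Fix a small absolute constant $\ell_0$. A simple closed geodesic $\alpha$ is \emph{short} if $\ell_\alpha<2\ell_0$. There are at most $N$ short geodesics. Let $\iota(z)$ be the minimum of $1$ and the injectivity radius at $z$. With $\alpha$ running over short geodesics, put
\[ \Lambda(x):=\prod_\alpha \ell_\alpha^{-1},\qquad \lambda(x):=\sum_\alpha\ell_\alpha^{-1},\qquad
\|\mu\|_*^2:=\|\mu\|^2+\sum_\alpha|\partial\log\ell_\alpha(\mu)|^2. \]
The integral of $\iota^{-2}$ over the collar of a short $\alpha$ is comparable to $\ell_\alpha^{-1}$, and $\iota\geq c$ outside these collars. By \cite[\S3]{BW},
\begin{equation}\label{sup}
|\mu(z)|^2\leq C\|\mu\|^2/\iota(z),\qquad \|\mu\|_\infty\leq C\|\mu\|_* .
\end{equation}
For the second inequality, expand $\mu$ in a Laurent series on a collar. The nonconstant part is bounded by $C\|\mu\|$ \cite[Proposition 3.3]{BW}, and the constant term by $C|\partial\log\ell_\alpha(\mu)|$, by Gardiner's formula.

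Let $P_\alpha(z)=\sum e^{-2d(z,\tilde\alpha)}$, summed over the lifts $\tilde\alpha$ of $\alpha$. The estimates of Wolpert and the formulas of Gardiner and Riera \cite[\S\S1.2, 2.3]{Wol08} give
\begin{equation}\label{wolpert}
|\nabla\ell_\alpha|\leq CP_\alpha,\qquad
\frac{2|\partial\ell_\alpha(\mu)|^2}{\ell_\alpha}\leq\ddb\ell_\alpha(\mu)\leq\Hess\ell_\alpha(\mu)\leq C\int|\mu|^2P_\alpha ,
\end{equation}
and $\langle\nabla\ell_\alpha,\nabla\ell_\beta\rangle\geq\frac2\pi\ell_\alpha\delta_{\alpha\beta}$ for disjoint or equal simple geodesics. Summing over short geodesics, we have
\begin{equation}\label{weights}
\int P_\alpha\leq C\ell_\alpha,\qquad \sum_\alpha P_\alpha\leq C,\qquad \sum_\alpha P_\alpha/\ell_\alpha\leq C/\iota .
\end{equation}
The first bound follows by unfolding. For the others, a lift whose collar contains $z$ contributes at most $C\ell_\alpha^2/\iota(z)^2$ to $P_\alpha(z)$. A lift whose collar is at distance $d>0$ contributes at most $C\ell_\alpha^2e^{-2d}$, and these numbers $e^{-2d}$ have bounded sum because the collars are disjoint. Note that \eqref{wolpert} and \eqref{weights} give $\|\nabla\ell_\alpha\|^2\leq C\ell_\alpha$ for short $\alpha$.

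\begin{lem}\label{det}
If a quadratic form $Q$ on $T_x\T$ satisfies $0\leq Q(\mu)\leq A\|\mu\|_\infty^2$, then
\[ \det(1+Q)\leq\Lambda(x)^Ce^{CA}. \]
\end{lem}

\begin{proof}
Let $(\mu_i)$ be orthonormal for $\|\cdot\|_*$. By \eqref{sup}, $\sum|\mu_i|^2\leq C$ pointwise. The little Grothendieck theorem \cite[\S5]{Pis} says that an operator $B$ from $L^\infty$ to a Hilbert space satisfies $\sum\|Bf_i\|^2\leq C\|B\|^2\|\sum|f_i|^2\|_\infty$. Taking $B=Q^{1/2}\Pi$ gives $\sum Q(\mu_i)\leq CA$. So $\|\cdot\|_*^2+Q$ has determinant at most $e^{CA}$ relative to $\|\cdot\|_*^2$. The latter form has determinant at most $\prod_\alpha(1+C/\ell_\alpha)^2\leq\Lambda^C$ relative to $\|\cdot\|^2$.
\end{proof}

\subsection{Retraction to the thick part}
Choose a smooth nondecreasing function $\eta$ with $\eta(t)=t$ for $t\leq\log\ell_0$ and $\eta(t)=0$ for $t\geq\log2\ell_0$. Following \cite{McM}, put $u=\sum_\alpha\eta(\log\ell_\alpha)\leq0$. Then $|u+\log\Lambda|\leq Cg$, and \eqref{wolpert} and \eqref{weights} give
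\begin{equation}\label{u}
\|\mu\|_*^2-C\|\mu\|^2\leq\ddb u(\mu)\leq Cg\|\mu\|_\infty^2,\qquad|\partial u(\mu)|^2\leq Cg\|\mu\|_*^2 .
\end{equation}
Let $r:\T\to\T$ be the time-one map of the flow of $\nabla u$. It is equivariantly homotopic to the identity. Let $\K\subset\T$ be the set of surfaces with systole greater than $\ell_0/2$.

\begin{lem}\label{retract}
We have $r(\T)\subset\K$. The singular values $a_i$ of $Dr$ at $y$ satisfy $\sum|\log a_i|\leq C\log\Lambda(y)$. There is a map $y\to r(y)$, compatible with the markings, whose dilatation at $z$ is at most $C\iota(z)^{-C}$.
\end{lem}

\begin{proof}
By Riera's inequality, lengths below $4\ell_0$ do not decrease along the flow, and lengths below $\ell_0$ increase at speed at least $2/\pi$. So the flow exists for positive time, no geodesic becomes short, and $r(\T)\subset\K$. Also $\ell_\alpha(t)\geq c(\ell_\alpha(0)+t)$ for short $\alpha$ and $t\leq1$, so $\int_0^1\lambda\,dt\leq C\log\Lambda(y)$. By \eqref{sup}--\eqref{weights}, the trace norm of $\Hess u$ is at most
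\[ C\sum_\alpha\Big(\ell_\alpha^{-1}+\ell_\alpha^{-1}\int P_\alpha/\iota\Big)\leq C\lambda . \]
Integrating the linearized flow proves the second claim.

Lift the flow line horizontally to a path of hyperbolic metrics on $\Sigma$. Its pointwise speed is at most $C/\iota_t$, by \eqref{weights}. Integrating along a shortest loop gives $|\partial_t\iota_t|\leq C$. Since also $\iota_t\geq ct$, we have $\iota_t\geq c(\iota_0+t)$. The logarithm of the dilatation of the identity map is thus at most $C\int_0^1dt/(\iota_0+t)$.
\end{proof}

\section{The $L^2$ period map}\label{period}

Let $\cH$ be the first reduced complex $L^2$-cohomology of the universal cover of $\Sigma$, with the Hermitian form $q(\alpha,\beta)=i\int\alpha\wedge\bar\beta$. A point $x\in\T$ makes it a Hilbert space $\cH_x=F_x\oplus\bar F_x$, where $F_x$ consists of the $L^2$ holomorphic one-forms on the disc $\tilde x$.

Bounded operators commuting with $\pi_1\Sigma$ have a von Neumann trace. We normalize it so that $F_x$ has dimension $1$. On $F_x$ it is given by $\tr A=\avg_{z\in x}\langle Ak_z,k_z\rangle$, where $k_z$ is the unit reproducing kernel. The norms $\|A\|_p=(\tr|A|^p)^{1/p}$ satisfy H\"older's inequality.

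Let $I_{xy}:\cH_x\to\cH_y$ be the identity of $\cH$, and put $\varrho_p(x,y)=\|I_{xy}\|_p$. This is invariant under the diagonal action of $\Gamma$. It is symmetric because $I_{xy}$ preserves $q$, and
\begin{equation}\label{holder}
\varrho_p(x,z)\leq\varrho_{2p}(x,y)\,\varrho_{2p}(y,z).
\end{equation}
In block form,
\[ I_{xy}=\begin{pmatrix}\sigma&\sigma'\\ \bar\sigma'&\bar\sigma\end{pmatrix},\qquad
\sigma\sigma^*-\sigma'\sigma'^*=1,\qquad\sigma^*\sigma-\bar\sigma'^*\bar\sigma'=1 . \]
Define $s_0=\tr\log|\sigma|$, and $s_p=\log\|\sigma\|_p$ for even $p\geq2$. Then $0\leq s_0\leq s_p$ and $e^{s_p}\leq\varrho_p\leq4e^{s_p}$. We regard these as functions on $\T\times\overline\T$, where the second factor has the conjugate complex structure.

\begin{prop}\label{psh}
For every even $p\geq0$ the function $s_p$ is smooth, and
\[ |\partial s_p(\mu,\nu)|^2\leq\ddb s_p(\mu,\nu)\leq C_p(\|\mu\|_\infty^2+\|\nu\|_\infty^2). \]
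There is an absolute constant $c_0$ such that $c_0(g-1)\,\ddb s_0(\mu,\nu)=\|\mu\|^2+\|\nu\|^2$.
\end{prop}

\begin{proof}
Consider the holomorphic disc $(x^{t\mu},y^{\bar t\nu})$. Solving $d(\theta+t\mu\theta)=0$ for $(1,0)$-forms $\theta$ by a Neumann series shows that $F_{x^{t\mu}}$ is the graph of an operator $Z:F_x\to\bar F_x$ which is holomorphic in $t\mu$. Its derivative $\dot Z$ at $0$ is multiplication by $\mu$ followed by projection. Likewise $F_{y^{\bar t\nu}}$ is the graph of an operator $W$, and $W^*$ is holomorphic in $t$. Up to unitary factors, the block $\sigma$ at time $t$ is
\[ (1-W^*W)^{-1/2}\,h\,(1-Z^*Z)^{-1/2},\qquad h=\sigma+\sigma'Z-W^*\bar\sigma'-W^*\bar\sigma Z . \]
This proves smoothness.

Put $w=|\sigma|^p/\tr|\sigma|^p$ and $w'=\sigma w\sigma^{-1}$. Both are positive of trace $1$. Reading $\log\|h\|_0$ as $\tr\log|h|$, we get
\[ s_p=\log\|h\|_p+J|t|^2+O(|t|^3),\qquad J=\tfrac12\big(\tr w\dot Z^*\dot Z+\tr w'\dot W^*\dot W\big). \]
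Since $h$ is holomorphic, $\log\|h\|_p$ is subharmonic, and it is harmonic if $p=0$. So $\ddb s_p\geq J$, with equality for $p=0$. Next,
\[ \partial s_p=\tfrac12\tr(w\sigma^{-1}\dot h)=\tfrac12\tr(w\sigma^{-1}\sigma'\dot Z)-\tfrac12\tr(w'\dot W^*\bar\sigma'\sigma^{-1}). \]
The operators $\sigma^{-1}\sigma'$ and $\bar\sigma'\sigma^{-1}$ are contractions, so $|\partial s_p|^2\leq J$ by Cauchy--Schwarz. The upper bound for $\ddb s_p$ follows by differentiating $\tr(h^*h)^{p/2}$ and using H\"older's inequality, since $\|\dot h\|_p\leq(\|\mu\|_\infty+\|\nu\|_\infty)\|\sigma\|_p$.

Finally, $\tr\dot Z^*\dot Z$ is an absolute multiple of the average over $z\in x$ of $\mu(z)\int_{\tilde x}\overline{\mu(z')}B(z,z')^2$, where $B$ is the Bergman kernel of the disc. As $B^2$ is a multiple of the reproducing kernel for quadratic differentials, this average is $c\|\mu\|^2/(g-1)$.
\end{proof}

We next relate $\varrho_p$ to hyperbolic geometry. For $x,y\in\T$ put $E(z)=\|I_{xy}k_z\|^2\geq1$. By Jensen's inequality,
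\begin{equation}\label{energy}
\avg_xE^{p/2}\leq\varrho_p(x,y)^p\qquad(p\geq2).
\end{equation}
Let $\phi:\partial\tilde x\to\partial\tilde y$ be the equivariant boundary map. Call points of $\partial\tilde x$ \emph{$a$-separated at $z$} if their pairwise visual angles from $z$ are at least $a$.

\begin{lem}\label{centres}
The centres of the ideal triangles spanned by the $\phi$-images of the $a$-separated triples at $z$ form a set of diameter at most $C_aE(z)$. In particular, if $\alpha\in\pi_1\Sigma$ moves $z$ by at most $2$, then its translation length on $\tilde y$ is at most $CE(z)$.
\end{lem}

\begin{proof}
Take a disc coordinate $\zeta$ centred at $z$, so that $k_z$ is a fixed multiple of $d\zeta$. The harmonic representative of $d\zeta$ on $\tilde y$ is $dU$, where $U$ has boundary values $\zeta\circ\phi^{-1}$. So $U$ has Dirichlet energy $CE(z)$.

Let $I,I'$ be opposite arcs cut out by an $a$-separated quadruple. The test function $\min(1,C_a\operatorname{dist}(U,I))$ shows that the capacity between $\phi(I)$ and $\phi(I')$ is at most $C_aE(z)$. The geodesics spanning the other two image arcs are therefore at distance at most $C_aE(z)$. This holds for both pairs of opposite arcs. Hence the centres of the four triangles in the image quadruple are within $C_aE(z)$ of one another.

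Any two $a$-separated triples are joined by six changes of one vertex, through $(a/100)$-separated quadruples. This proves the first claim. For the second, compare a triple that is equilateral at $z$ with its translate by $\alpha$.
\end{proof}

\begin{prop}\label{tube}
There is an absolute even integer $p\geq16$ such that $s:=s_p$ has the following properties, for $x\in\K$ and $y\in\T$.
\begin{enumerate}
\item We have $\lambda(y)\leq Cge^{4s(x,y)}$, and hence $\log\Lambda(y)\leq Cg+12g\,s(x,y)$.
\item If $s(x,y)\leq R$, the geodesics that are short on $y$ have total length at most $C_Rg$ on $x$.
\item If $s(x,y)\leq R$, then $\varrho_8(x,r(y))\leq C_R$.
\end{enumerate}
\end{prop}

\begin{proof}
Use the function $E$ of the pair $(y,x)$. Lemma \ref{centres}, applied to the $\lfloor1/\iota(z)\rfloor$-th power of a shortest loop at $z\in y$, gives $E\geq c/\iota$. Thus
\[ \avg_y\iota^{-j/2}\leq C_j\,\varrho_j(x,y)^j\qquad(j\geq2). \]
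The case $j=4$ gives the bound for $\lambda$ in (1), and $\log\Lambda\leq3g\log(1+\lambda/3g)$ gives the rest. The collar of a short $\alpha$ contains a set of area $c$ on which $\alpha$ has displacement at most $2$. There $\ell_\alpha(x)\leq CE$, and integration gives (2).

Let $K$ be the dilatation in Lemma \ref{retract}, and put $I=I_{y\,r(y)}$. Then $I^*I$ is bounded above by the compression to $\cH_y$ of multiplication by $K$. By Jensen's inequality for traces,
\[ \varrho_{16}(y,r(y))^{16}\leq2\avg_yK^8\leq C\avg_y\iota^{-C}. \]
This is at most $C_R$ if $p$ is large enough. Now (3) follows from \eqref{holder}.
\end{proof}

\section{Thom forms for the diagonal}\label{thom}

Put $M=(\T\times\overline\T)/\Gamma$. It has complex dimension $2N$, and the diagonal $\Delta\cong\M_g$ has real dimension $2N$. We begin with a Thom form whose norm is too large by an exponential factor.

\begin{prop}\label{crude}
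There is a closed, locally square integrable $2N$-form $\tau$ on $M$, supported on pairs at Teichm\"uller distance at most $1$, with
\[ \int_{y\in\T}|\tau(x,y)|^2\leq C^g\Lambda(x)^C\qquad(x\in\T). \]
The current $\tau-[\Delta]$ bounds a current, supported on the same set of pairs, whose mass has density at most $C^g\Lambda(x)^C$ over $x\in\M_g$.
\end{prop}

\begin{proof}
Let $U$ be the Mathai--Quillen form \cite{MQ} of the tangent bundle of $\T$, with Gaussian factor $e^{-a\|\mu\|^2}$. Up to normalizing constants it is the Berezin integral of $\exp(-a\|\mu\|^2+\sqrt a\,\nabla\mu+\mathcal R)$. The curvature is \cite{Wol86}
\[ \mathcal R_{i\bar jk\bar l}=\int D(\mu_i\bar\mu_j)\mu_k\bar\mu_l+D(\mu_i\bar\mu_l)\mu_k\bar\mu_j , \]
where $D$ has a positive kernel and $D1=1$. By \eqref{sup}, $\mathcal R$ is an integral of decomposable tensors of total $\|\cdot\|_*$-norm at most $Cg$. So $\exp\mathcal R$ has $\|\cdot\|_*$-norm at most $e^{Cg}$, and $|U|\leq C_a^g\Lambda^Ce^{-a\|\mu\|^2}$.

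Define a pointwise truncation $\Theta$ and a map $F:T\T\to\T\times\T$ by
\[ \Theta(\mu)=\frac{\arctan|\mu|}{20|\mu|}\,\mu,\qquad F(x,\mu)=(x,x^\xi),\quad\xi=\Pi\Theta(\mu). \]
Note that $\|\xi\|_\infty<1/4$. The derivative $\Theta'$ is symmetric, and $c(1+|\mu|^2)^{-1}\leq\Theta'\leq1$. So $\mu\mapsto\xi$ is the gradient of a strictly convex function, and $F$ is an equivariant diffeomorphism onto an open set. We claim that
\begin{equation}\label{jacobian}
\det(1+DF^*DF)+|\det DF|^{-1}\leq\Lambda(x)^Ce^{C(g+\|\mu\|^2)} .
\end{equation}

Move $x$ in a direction $\nu$, along a horizontal path of hyperbolic metrics on $\Sigma$. View Beltrami differentials as trace-free symmetric tensors, identified isometrically along the path. Then $\Pi$ is the projection onto the kernel of the divergence. By the Bochner formula in curvature $-1$, the divergence has a right inverse of norm at most $C$. Its variation is a first order operator with coefficients bounded by the $C^1$ norm of $\nu$. Cauchy's estimates bound that norm by $C\|\nu\|_\infty$, and they bound $\|\nabla\Pi f\|$ by $C\|f\|$. Hence $\|\dot\Pi\|\leq C\|\nu\|_\infty$ on $L^2$.

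The covariant derivative of $\mu$ is $\Pi(\dot\mu+O(|\nu||\mu|))$; see \cite{Tro}. For parallel $\mu$ we obtain $\|\dot\mu\|\leq C\|\nu\|_\infty\|\mu\|$, and then $\|\dot\xi\|\leq C\|\nu\|_\infty(\sqrt g+\|\mu\|)$. The velocity of $x^\xi$ is represented by a Beltrami differential bounded pointwise by $C(|\nu|+|\dot\xi|)$. So for a vector with horizontal part $\nu$ and vertical part $\nu'$,
\[ \|DF(\nu,\nu')\|^2\leq C(g+\|\mu\|^2)\|\nu\|_\infty^2+C\|\nu'\|^2 . \]
Lemma \ref{det} now bounds the first term of \eqref{jacobian}.

The second term is the product of $\det(\Pi\Theta'\Pi)^{-1}$ and the Jacobian of the Bers embedding at $x^\xi$. We have $(\Pi\Theta'\Pi)^{-1}\leq\Pi\Theta'^{-1}\Pi$, and this quadratic form is at most $C(g+\|\mu\|^2)\|\cdot\|_\infty^2$. The Bers embedding pulls $\|\cdot\|^2$ back to a form bounded by $Cg\|\cdot\|_\infty^2$. As $\Lambda(x^\xi)\leq C^g\Lambda(x)$, Lemma \ref{det} bounds both factors. This proves \eqref{jacobian}.

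Take $a$ to be a large absolute constant, and let $\tau=F_*U$, extended by zero. The Gaussian absorbs the factors in \eqref{jacobian}. This gives the $L^2$ bound, and shows that $\tau$ is closed as a current. The homotopy $(x,x^{t\xi})$, $0\leq t\leq1$, obeys the same derivative bounds and supplies the bounding current.
\end{proof}

Fix $c_1\leq1/24$ so small that $c_1\ddb u\geq c_1\|\cdot\|_*^2-\|\cdot\|^2$. For $0<\eps<1/2$ define on $M$
\[ \Phi=c_0(g-1)s_0+\eps\big(gs+c_1u(x)+c_1u(y)\big),\qquad\omega'=i\ddb\Phi . \]
By Proposition \ref{psh} and \eqref{u},
\[ (1-\eps)\|\cdot\|^2+\eps c_1\|\cdot\|_*^2+\eps g\,\ddb s\ \leq\ \ddb\Phi\ \leq\ \|\cdot\|^2+C\eps g\|\cdot\|_\infty^2 . \]
For fixed $g$ and $\eps$, the K\"ahler metric $\omega'$ is thus comparable to the product Teichm\"uller metric, and in particular complete. The gradient bounds in Proposition \ref{psh} and \eqref{u} give an absolute constant $C_0$ with
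\begin{equation}\label{selfbounded}
|\partial\Phi|_{\omega'}^2\leq C_0g .
\end{equation}
In the middle degree, a change of metric with eigenvalues $a_i$ changes $L^2$ densities by a factor of at most $\prod\max(a_i,a_i^{-1})$. So Lemma \ref{det} gives, for $2N$-forms $\gamma$,
\begin{equation}\label{distortion}
|\gamma|_{\omega'}^2\,d\mathrm{vol}_{\omega'}\leq e^{C\eps g}\big(\Lambda(x)\Lambda(y)\big)^C|\gamma|^2\,d\mathrm{vol}.
\end{equation}

Call a form $\gamma$ \emph{rapidly decreasing} if $\Lambda(x)^j\gamma$ is square integrable on every Teichm\"uller-bounded neighbourhood of $\Delta$, for every $j$. The Euler characteristic enters through the next lemma.

\begin{lem}\label{gromov}
If $\gamma$ is a closed, rapidly decreasing $2N$-form in $L^2(M,\omega')$, then
\[ \Big|\int_M\tau\wedge\gamma\Big|^2\leq\chi_g\|\gamma\|_{\omega'}^2 . \]
\end{lem}

\begin{proof}
Here $g$ is fixed. By \cite{McM}, the Teichm\"uller metric is comparable to an invariant metric of bounded geometry and finite covolume. The reduced $L^2$-cohomology of $\T$ for any comparable metric has total $\Gamma$-dimension $\chi_g$ \cite{CG,Gro,McM}.

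View $\gamma$ as the kernel of a $\Gamma$-Hilbert--Schmidt operator $G$ on forms on $\T$. It commutes with $d$ up to sign. Let $S$ be a smoothing operator of finite propagation for the metric of bounded geometry, chain homotopic to the identity by a bounded operator of finite propagation. A suitable function of the Laplacian has these properties. The kernel $\gamma'$ of $SGS$ differs from $\gamma$ by the differential of a rapidly decreasing form.

All the metrics involved differ by powers of $\Lambda$, and the multiplicity of $\T\to\M_g$ on a unit Teichm\"uller ball is at most a constant times a power of $\Lambda$. So $\gamma'$ also decreases rapidly pointwise. Proposition \ref{crude} and Stokes' theorem give $\int\tau\wedge\gamma=\int_\Delta\gamma'$. Up to sign, this is the $\Gamma$-supertrace of $SGS$. The contributions of exact and coexact forms cancel, which leaves the supertrace of $G$ on reduced cohomology.

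Let $\omega''=i\ddb(\Phi-\eps gs)$. This is a product metric, comparable to $\omega'$. Computing the supertrace with its harmonic projection and applying Cauchy--Schwarz gives
\[ \Big|\int\tau\wedge\gamma\Big|^2\leq\chi_g\,\|[\gamma]\|_{\omega''}^2 , \]
where $[\gamma]$ is the reduced $L^2$ class and has the quotient norm.

It remains to see that $\omega'$ and $\omega''$ define the same quotient norm. Both forms are differentials of bounded forms. For either metric, the product of the K\"ahler form with an $L^2$ harmonic form is therefore harmonic and $L^2$-exact, hence zero. So harmonic $2N$-forms are primitive. One of type $(a,b)$ then has squared norm $|\int\alpha\wedge\bar\alpha|$, which depends only on its reduced class. Since both harmonic projections preserve types, the two norms agree.
\end{proof}

The main analytic result localizes Lemma \ref{gromov} to a tube. The proof extends a closed form from the tube to all of $M$, with an error so small near $\Delta$ that the large norm of $\tau$ does no harm.

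\begin{thm}\label{local}
For $0<\eps<1/2$ there is $R_\eps$ with the following property. Let $U_\eps\subset M$ be the set where $x\in\K$ and $s(x,y)\leq R_\eps$. Let $\gamma$ be a smooth closed $2N$-form on $M$ that vanishes unless $x\in\K$. Then
\[ \Big|\int_\Delta\gamma\Big|^2\leq C_\eps\,e^{C\eps g}\,\chi_g\int_{U_\eps}\big(\Lambda(x)\Lambda(y)\big)^C|\gamma|^2 . \]
\end{thm}

\begin{proof}
In this proof, norms and adjoints refer to $\omega'$. Put
\[ \psi=-tg\exp(-\Phi/2C_0g), \]
with $t$ to be chosen, and let $\psi',\psi''$ be its derivatives with respect to $\Phi$. On the support of $\tau$ we have $\Phi\leq C_1g-\eps c_1\log\Lambda(x)$ for an absolute $C_1$, so $\psi\leq-ct(g+\eps\log\Lambda(x))$ there. By Proposition \ref{crude}, \eqref{distortion} and the volume bound, we can fix $t=t(\eps)$ so that
\begin{equation}\label{small}
\int|\tau|^2e^\psi\leq\chi_g .
\end{equation}
Then fix $R\geq C_1$ with $te^{-R/2C_0}\leq\eps$.

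We need H\"ormander's estimate for $d$ in place of $\bar\partial$. Let $f=\psi/2$ and write
\[ D=e^{-f}de^f=D'+D'',\qquad D'=\partial+\bar\partial f\wedge,\qquad D''=\bar\partial+\partial f\wedge . \]
Let $L^*$ be the adjoint of $\omega'\wedge$. The K\"ahler identities give $[L^*,D']=iD''^*$ and $[L^*,D'']=-iD'^*$. Since $D'^2=-D''^2=\ddb f$, both anticommutators $\{D',D''^*\}$ and $\{D'',D'^*\}$ equal $[i\ddb f,L^*]$. With $D^c=i(D''-D')$ we obtain
\[ \{D,D^*\}=\{D^c,D^{c*}\}+2[i\ddb\psi,L^*]. \]
Now $i\ddb\psi=\psi'\omega'+\psi''\,i\partial\Phi\wedge\bar\partial\Phi$. On forms of degree $2N+1$, \eqref{selfbounded} gives
\[ [i\ddb\psi,L^*]\geq\psi'-|\psi''|C_0g=\psi'/2 . \]
The metric is complete. So the usual duality argument solves $dv=\beta$, for a closed $(2N+1)$-form $\beta$, with
\[ \int|v|^2e^{-\psi}\leq\int|\beta|^2e^{-\psi}/\psi' \]
whenever the right side is finite.

Let $\theta$ be a fixed cutoff function of $\Phi/g$, equal to $1$ for $\Phi\leq Rg$ and to $0$ for $\Phi\geq(R+1)g$. For $x\in\K$, Proposition \ref{tube}(1) and $c_1\leq1/24$ give $\Phi\geq\eps g(s/2-C)$. So $\theta\gamma$ is supported in $U_\eps$, for suitable $R_\eps$.

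Solve $dv=d\theta\wedge\gamma$. On the support of $d\theta$ we have $|\psi|\leq\eps g$, $\psi'\geq c_\eps$ and $|d\theta|\leq C$. As $\psi<0$ everywhere,
\[ \|v\|^2\leq\int|v|^2e^{-\psi}\leq C_\eps e^{\eps g}\int_{U_\eps}|\gamma|^2 . \]
Near $\Delta$ the weight $e^{-\psi}$ grows faster than every power of $\Lambda$, so the closed form $\theta\gamma-v$ is rapidly decreasing. Since $\theta=1$ on the support of $\tau$,
\[ \int_\Delta\gamma=\int\tau\wedge(\theta\gamma-v)+\int\tau\wedge v . \]
Bound the first term by Lemma \ref{gromov}, and the second by \eqref{small} and Cauchy--Schwarz. Then return to the Weil--Petersson metric by \eqref{distortion}.
\end{proof}

\section{Counting triangulations}\label{counting}

For each $x\in\K/\Gamma$ choose, measurably, a Delaunay triangulation $G_x$ on a maximal $(\ell_0/100)$-separated set. Its edge lengths, angles and triangle areas lie between positive absolute constants. It has bounded degree and between $g$ and $Cg$ vertices. In this section, a \emph{triangulation} is an isomorphism type that arises in this way.

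\begin{defn}
A set of triangulations, given for each $g$, is \emph{negligible} if it has at most $g^{(2-a)g}$ elements for some $a>0$ and all large $g$. A subset of $\K/\Gamma$ is negligible if its set of triangulations is.
\end{defn}

\begin{defn}
An \emph{$R$-map} $f:G\to G'$ is a homotopy equivalence of surfaces that sends vertices to vertices and edges to edge paths, together with integer weights $E(v)\geq1$ on the vertices of $G$, such that:
\begin{enumerate}
\item $\sum_vE(v)^2\leq Rg$;
\item the image of each edge at $v$ has length at most $E(v)$;
\item for every $k$, each vertex of $G'$ is the image of at most $2^k$ vertices of weight at most $k$.
\end{enumerate}
\end{defn}

\begin{lem}\label{discretize}
If $x,y\in\K$ and $\varrho_4(x,y)\leq R$, then the change of marking is homotopic to a $C_R$-map $G_x\to G_y$.
\end{lem}

\begin{proof}
Work equivariantly in the universal covers. For each vertex $v$ choose a triple of ideal points that is equilateral at $v$. Let $f(v)$ be a vertex nearest to the centre of its $\phi$-image, and send edges to shortest edge paths. Let $E_v$ be the minimum of $E$ on the ball of radius $\ell_0/200$ about $v$. Then $\sum E_v^2\leq C_Rg$ by \eqref{energy}. By Lemma \ref{centres}, edges at $v$ have images of length at most $CE_v$.

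Suppose $f(v)=w$ and $E_v\leq k$. By Lemma \ref{centres}, points that are $\frac1{10}$-separated at $v$ have images that are $e^{-Ck}$-separated at $w$. Take $\lceil10e^{Ck}\rceil$ equally spaced ideal points around $w$. Their preimages meet every arc of angle $\frac1{10}$ at $v$, so three of them span a triangle centred within bounded distance of $v$. There are thus at most $Ce^{3Ck}$ such vertices $v$. Take the weight of $v$ to be a large fixed multiple of $\lceil E_v\rceil$.
\end{proof}

\begin{lem}\label{exponential}
Given $G'$, there are at most $C_R^g$ pairs consisting of a triangulation $G$ and a homotopy class of $R$-maps $G\to G'$. The points of $\K/\Gamma$ with a given triangulation have volume at most $C^g$.
\end{lem}

\begin{proof}
Record a rooted plane spanning tree of $G$, with the remaining half-edges attached. Record the weights and the image of the root. For each half-edge, record the sequence of turns made by its image path. This leaves $C_R^g$ possibilities. It determines $f$ on the vertices, and the image of the far end of each half-edge. That end is specified by its weight $k$ and one of $2^k$ choices, at a total cost of $C_R^g$.

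For the volume, round the edge lengths to multiples of a small constant. This covers the set by $C^g$ sets of the form $\{x^\xi:\|\xi\|_\infty\leq1/4\}$. Each is a $C$-Lipschitz image of part of a Euclidean ball of radius $C\sqrt g$ and dimension $2N$, and so has volume at most $C^g$.
\end{proof}

A \emph{spine} $H$ of $G$ is obtained from the one-skeleton by deleting the edges crossed by a spanning tree of the dual graph. It is a connected ribbon graph of cycle rank $2g$. Its complement is a polygon, so it determines $G$ up to $C^g$ choices. There are $C^g$ possibilities for a planar spanning subgraph of $H$ together with the cyclic orders at the vertices, and each further edge costs a factor of at most $Cg$. Hence there are at most $C^gg^{2g}$ triangulations. At most $C^gg^{2g-j}$ of them have a spine containing $j$ disjoint cycles.

\begin{lem}\label{loops}
Fix $\ell$ and $\eta>0$. The triangulations with at least $\eta g$ vertices within distance $\ell$ of an essential edge loop of length at most $\ell$ form a negligible set.
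\end{lem}

\begin{proof}
The degrees are bounded, and freely homotopic essential loops of bounded length lie at bounded distance from each other. So we find $k\geq c_{\ell,\eta}\,g$ disjoint, pairwise non-isotopic essential simple cycles.

Let $b_1$ be the cycle rank of the dual graph of this multicurve, and $V_+$ the number of complementary pieces of positive genus. Every planar piece has at least three boundary curves, so there are at most $2k/3$ planar pieces. Thus $b_1+V_+\geq k/3$. Choose $b_1$ of the cycles with connected complement, and a nonseparating cycle inside each piece of positive genus. After a barycentric subdivision, these are disjoint edge cycles with connected complement, so they lie in a spine. The count above, applied to the subdivision, gives at most $C^gg^{2g-k/3}$ triangulations.
\end{proof}

\begin{prop}\label{rigid}
Fix $R$ and $\delta>0$. Outside a negligible set, a triangulation $G$ has at most $e^{\delta g}$ homotopy classes of $R$-maps $G\to G$.
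\end{prop}

\begin{proof}
We use constants chosen in the order
\[ \eta,\quad A,\quad L,\quad w,\quad B,\quad D_0,\quad D_1,\quad\rho,\quad h,\quad\ell,\quad\eta', \]
each depending on $R$, $\delta$ and its predecessors. The constants $\eta,\rho,\eta'$ are small and the others are large. By Lemma \ref{loops}, we may assume that at most $\eta'g$ vertices lie within distance $\ell$ of an essential loop of length at most $\ell$. Call these vertices \emph{singular}.

Let $f:G\to G$ be an $R$-map, and let $\Omega_D$ be the set of vertices that $f$ moves by more than $D$ in the graph metric. The displacement changes by at most $1+E(v)$ along an edge at $v$. So the edge boundaries satisfy $\sum_D|\partial\Omega_D|\leq C_Rg$. Since the harmonic series diverges, some $D\in[D_0,D_1]$ has $|\partial\Omega_D|\leq\eta g/D$. Put $\Omega=\Omega_D$. We show that maps with $|\Omega|\leq\eta g$ fall into at most $e^{\delta g}$ classes, and that triangulations admitting a map with $|\Omega|>\eta g$ are negligible.

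\smallskip
\emph{Step 1: the case $|\Omega|\leq\eta g$.}
Homotope $f$ by dragging $f(v)$ to $v$ along a shortest path, for each $v\notin\Omega$. Call an edge \emph{exceptional} if it has an end that lies in $\Omega$, is singular, or has weight greater than $D$. Any other edge forms, with its new image, a loop of length at most $3D+1$. This loop is inessential, so we may assume that $f$ fixes the edge.

By Cauchy--Schwarz, the number of exceptional edges and the total length of their new images are at most
\[ C\big(\eta+\sqrt{R\eta}+R/D_0+D_1\eta'\big)g . \]
Every vertex of $\Omega$ is joined to a fixed vertex by exceptional edges. So the class of $f$ is determined by $\Omega$, the set of exceptional edges, and the turns made by their images. The coefficient of $g$ above can be made arbitrarily small, so there are at most $e^{\delta g}$ possibilities.

\smallskip
\emph{Step 2: a spine adapted to $f$.}
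Assume now that $|\Omega|>\eta g$. Balls of radius $w$ in the dual graph contain at least $w^2$ triangles, unless their centre has a singular vertex. So a maximal set of triangles at pairwise distance greater than $2w$ has at most $Cg/w^2$ elements. Join them by a dual tree $W$ with at most $Cg/w$ edges. Extend $W$ to a spanning tree by shortest paths to $W$, and let $H$ be the resulting spine. The ends of any edge not crossed by $W$ are joined in $H$ by a path of length at most $2^{2w}+1$.

Call an edge $e$ of $H$ \emph{tame} if its ends lie in $\Omega$ and have weight at most $L$, and $f(e)$ does not cross $W$. By condition (3), a given edge lies on the images of at most $C^L$ edges with ends of weight at most $L$. So all but $CRg/L^2+C^Lg/w$ of the edges of $H$ inside $\Omega$ are tame. For tame $e$, replace $f(e)$ by a path $\hat f(e)$ in $H$ with the same ends. We can choose $B=B(L,w)$ so that these paths have length at most $B$, and each edge lies on at most $B$ of them.

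Let $n_1$ and $n_2$ count the edges and triangles of $G$ with all vertices in $\Omega$. Then $3n_2\leq2n_1$. At most $n_2+|\partial\Omega|$ of these edges lie outside $H$. Summing the angles of the hyperbolic triangles gives $2\pi|\Omega|\leq(\pi-c)n_2+\pi|\partial\Omega|$. So $H$ has at least $(1+c)|\Omega|-C|\partial\Omega|$ edges inside $\Omega$. It follows that at least $|\Omega|+c\eta g$ edges are tame and have no singular end.

Among the graphs formed by such edges, let $H_1$ maximize
\[ \#\text{edges}-(1+1/A)\,\#\text{vertices}. \]
The maximum is at least $c\eta g$. By maximality, $H_1$ has no vertex of degree less than $2$, and no run of more than $A$ vertices of degree $2$. Cycles in a spine are essential, so $H_1$ has girth greater than $\ell$. Hence each end of an edge $e\in H_1$ is the root of a tree embedded in $H_1-e$ of the following kind: a stem followed by binary branching to depth $h$, with every branch a path of length at most $A+1$.

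\smallskip
\emph{Step 3: recoverable edges.}
Fix a spanning tree of $H$. At least $c\eta g$ edges of $H_1$ lie outside it. Put each of these in a set $Y$ with probability $\rho$, and put each vertex in a set $Z$ with probability $\rho^2$, all independently. Say that an edge \emph{obstructs} a path in $H_1$ if it lies on the path or on its image under $\hat f$. Call $e\in Y$ \emph{recoverable} if $\hat f(e)$ avoids $Y$, and each end of $e$ is joined to $Z$ by a path in $H_1$ that no edge of $Y$ obstructs.

Condition on $e\in Y$. We claim that $e$ is recoverable with probability at least $1/2$. Vertices of $\Omega$ move by more than $D$, so $e\notin\hat f(e)$. Thus $\hat f(e)$ meets $Y$ with probability at most $B\rho$.

Consider the tree at one end of $e$. Each edge obstructs at most $B+1$ of its branches, and each branch is obstructed by at most $(A+1)(B+1)$ edges. The edge $e$ itself obstructs only branches of depth at least $(D-B-1)/(A+1)\geq2B+2$. There are at most $4^j$ minimal sets of $j$ branches separating the root from the leaves, and each lies at depth at most $j$. So $e$ obstructs at most half of such a set. To obstruct the rest takes at least $j/(2B+2)$ further edges of $Y$. The probability that every path from the root to a leaf is obstructed is therefore at most
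\[ \sum_{j\geq1}4^j\,2^{(A+1)(B+1)j}\,\rho^{\,j/(2B+2)}<\frac1{10}. \]
An unobstructed path to a leaf misses $Z$ with probability at most $(1-\rho^2)^h<1/10$. This proves the claim.

Let $Y'$ be the set of recoverable edges. The expectation of $|Y'|-|Z|$ is at least $(c\eta\rho-C\rho^2)g$. So for some choice we have $|Y'|-|Z|\geq ag$, where $a=a(R,\delta)>0$.

\smallskip
\emph{Step 4: encoding $G$.}
Record $H-Y'$ with the half-edges of $Y'$ attached. This graph is connected of cycle rank $2g-|Y'|$, so there are at most $C^gg^{2g-|Y'|}$ possibilities. Record $H_1$, $Z$, and the turns of each path $\hat f(e)$ in both directions, in $C_{R,\delta}^g$ ways. Record $f|_Z$, in $(Cg)^{|Z|}$ ways.

Following unobstructed paths now determines $f$ at both ends of every edge of $Y'$. Given a half-edge of $e\in Y'$, following $\hat f(e)$ determines the image of the other end. By condition (3), this leaves at most $2^L$ choices for that end. So there are at most $C_{R,\delta}^g\,g^{(2-a)g}$ possibilities for $H$, and hence for $G$.
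\end{proof}

\section{Proof of Theorem A}\label{proof}

The lower bound is that of \cite{HZ}, so it suffices to prove \eqref{main}. We may replace $e^{\delta g}$ by $e^{C\delta g}$. We may also assume that $g$ is large in terms of $\delta$ alone, since for each fixed $g$ a finite cell structure gives a bound $O((2g)^k)$. Apply Theorem \ref{local} with $\eps=\delta<1/2$, and write $U=U_\delta$ and $X=(C_\delta g)^k\chi_g$.

By Proposition \ref{tube}(3), there is $R=R(\delta)$ such that $\varrho_8(x,r(y))\leq R$ whenever $x\in\K$ and $(x,y)$ lies in $U$ or in the support of $\tau$. Call two points of $\K/\Gamma$ \emph{neighbours} if they have lifts with $\varrho_8\leq R$. By Lemmas \ref{discretize} and \ref{exponential}, the neighbours of a negligible set form a negligible set, and
\[ n(x):=\#\{\varphi\in\Gamma:\varrho_4(x,\varphi x)\leq R^2\}\leq C_\delta^g . \]
By \eqref{holder}, each neighbour of $x$ has at most $n(x)$ lifts $y'$ with $\varrho_8(x,y')\leq R$. The same lemmas, with Proposition \ref{tube}(1) and Lemma \ref{retract}, show that $U$ is relatively compact in $M$ and that $\Lambda(y)\leq C_\delta^g$ on $U$.

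\begin{lem}\label{good}
There is a negligible set $B_0\subset\K/\Gamma$ such that, for $x\notin B_0$ and $(x,y)\in U$, the numbers $n(x)$, $\Lambda(x)$ and $\Lambda(y)$ are at most $e^{\delta g}$.
\end{lem}

\begin{proof}
For $n(x)$, use Lemma \ref{discretize} and Proposition \ref{rigid}. If $y$ has $j$ short geodesics, then $\log\Lambda(y)\leq j\log(C_\delta g/j)$ by Proposition \ref{tube}(1). So $\Lambda(y)>e^{\delta g}$ forces $j\geq c_\delta g$. By Proposition \ref{tube}(2), half of these geodesics have length at most $C_\delta$ on $x$. Each vertex of $G_x$ lies on boundedly many loops of bounded length, so Lemma \ref{loops} applies to $G_x$. The case $y=x$ is included.
\end{proof}

Give $\V^{\otimes k}$ the Hodge metric, and consider $L^2$ forms on $\K/\Gamma$ with coefficients in its complexification. Call a closed form \emph{admissible} if its class is restricted from $\M_g$. We write $1_B$ for multiplication by the indicator function of $B$.

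\begin{prop}\label{operators}
There are operators $S$ and $T$ that send each admissible form to a cohomologous closed form, and a constant $A=A(\delta)\geq1$, such that:
\begin{enumerate}
\item $\|(1-1_{B_0})T\|_{\HS}^2\leq e^{C\delta g}X$;
\item $\|S\|_{\HS}^2$ and $\|T\|_{\HS}^2$ are at most $A^{2g}X$;
\item if $B$ is negligible, then $\|1_BS\|_{\HS}^2\leq g^{-2ag}X$ for some $a>0$ and all large $g$;
\item the kernel of $T$ is supported on pairs of neighbours.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{local} and the Riesz representation theorem, there is a form $\kappa$ on $U$ with
\[ \int_U\big(\Lambda(x)\Lambda(y)\big)^{-C}|\kappa|^2\leq e^{C\delta g}\chi_g,\qquad\int_U\kappa\wedge\gamma=\int_\Delta\gamma \]
for all $\gamma$ as in that theorem. Using the flat trivialization of $\V$ over $\T$, and signs depending on the degree, define
\[ T\alpha(x)=\pm\int_{y\in\T}\kappa(x,y)\wedge(r^*\alpha)(y). \]
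Define $S$ in the same way from $\tau$. Then (4) holds.

Let $\alpha$ be admissible, and let $\beta$ be a smooth closed form of compact support in $\K/\Gamma$, with dual coefficients. Take $\gamma=\beta(x)\wedge\alpha'(y)$, where the smooth closed forms $\alpha'$ converge to $r^*\alpha$ locally in $L^2$. We get $\int\beta\wedge T\alpha=\int\beta\wedge r^*\alpha$. By de Rham duality, $T\alpha-r^*\alpha$ is exact on $\K/\Gamma$. Since $r$ is homotopic to the identity of $\M_g$, the form $T\alpha$ is cohomologous to $\alpha$. The same argument applies to $S$.

Next we bound parallel transport in $\V$ from $y'\in\K$ to $x\in\K$, when $\varrho_8(x,y')\leq R$. An orthonormal basis $(\theta_i)$ of harmonic one-forms on $y'$ satisfies $\sum|\theta_i|^2\leq C$ pointwise. Let $f:G_x\to G_{y'}$ be given by Lemma \ref{discretize}. The class of $\theta_i$ is represented on $x$ by the Whitney form of the cocycle $e\mapsto\int_{f(e)}\theta_i$. So the squared Hilbert--Schmidt norm of the transport is at most $C\sum E(v)^2\leq C_\delta g$.

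Change variables by $y'=r(y)$, using Lemma \ref{retract}. Then apply Cauchy--Schwarz to the sum over the at most $n(x)$ relevant lifts of $y'$. For measurable $B\subset\K/\Gamma$ this gives
\[ \|1_BT\|_{\HS}^2\leq(C_\delta g)^k\int_{x\in B}n(x)\int_{y\in\T}\Lambda(y)^C|\kappa(x,y)|^2 , \]
and likewise for $S$ and $\tau$. Now (1) follows from Lemma \ref{good}, and (2) for $T$ from the bounds preceding that lemma. Proposition \ref{crude} gives $\|1_BS\|_{\HS}^2\leq(C_\delta g)^kC_\delta^g\operatorname{vol}(B)$. With Lemma \ref{exponential}, this proves (3) and the rest of (2).
\end{proof}

We have no good bound for $T$ over $B_0$. Iteration makes up for this, and completes the proof.

\begin{proof}[Proof of Theorem A]
Restriction of cohomology from $\M_g$ to $\K/\Gamma$ is injective, since $r^*$ is a left inverse. Let $\mathcal A$ be the linear space of admissible forms that have least norm in their class. Its dimension is $\dim H^*(\M_g;\V^{\otimes k})$.

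Fix $J=J(\delta)$ with $Ae^{-\delta J}<1$. For $1\leq j\leq J$, let $B_j$ consist of $B_{j-1}$ and its neighbours. These sets are negligible. For $\alpha\in\mathcal A$ put $\alpha_j=T^jS\alpha$.

An operator of squared Hilbert--Schmidt norm at most $t^2Y$ has norm at most $t$ on a subspace of codimension at most $Y$. By Proposition \ref{operators}, there is therefore a subspace $\mathcal A'\subset\mathcal A$, of codimension at most $(2J+2)e^{C\delta g}X$, on which
\begin{align*}
\|\alpha_0\|&\leq A^g\|\alpha\|, & \|1_{B_J}\alpha_0\|&\leq g^{-ag}\|\alpha\|,\\
\|(1-1_{B_0})T\alpha_j\|&\leq e^{-\delta g}\|\alpha_j\|, & \|T1_{B_{J-j}}\alpha_j\|&\leq A^g\|1_{B_{J-j}}\alpha_j\|
\end{align*}
for $0\leq j<J$. By (4), we have $1_{B_{j-1}}T=1_{B_{j-1}}T1_{B_j}$. The right-hand column then gives $\|1_{B_{J-j}}\alpha_j\|\leq A^{jg}g^{-ag}\|\alpha\|$ for $j\leq J$, by induction. Combining this with the left-hand column,
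\[ \|\alpha_J\|\leq\Big((Ae^{-\delta J})^g+JA^{Jg}g^{-ag}\Big)\|\alpha\|\leq\tfrac12\|\alpha\| \]
for large $g$. But $\alpha_J$ is cohomologous to $\alpha$, which has least norm in its class. So $\mathcal A'=0$, and $\dim\mathcal A\leq(2J+2)e^{C\delta g}X$. This is \eqref{main}.
\end{proof}

\section{Heavy/light moduli spaces}\label{hassett}

We prove the two parts of Corollary B in turn. By Poincar\'e duality, $b$ is subadditive over stratifications of a smooth stack by smooth substacks.

\subsection{The open spaces}
Let $Y_{i,j}$ be the $j$-th fibre power over $\M_{g,i}$ of the universal curve. The Leray spectral sequence and \eqref{main} give $b(Y_{0,j})\leq C_\delta e^{\delta g}(C_\delta g+2)^j\chi_g$. The complement of $Y_{i+1,j}$ in $Y_{i,j+1}$ consists of $i$ copies of $Y_{i,j}$. By induction,
\begin{equation}\label{pointed}
b(\M_{g,j})\leq C_\delta e^{\delta g}(C_\delta g+2+j)^j\chi_g .
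\end{equation}
As recalled in \cite{KSY}, $\M_{g,m|n}$ has one stratum $\M_{g,m+j}$ for each partition of the light points into $j$ blocks. There are at most $\binom njn^{n-j}$ such partitions. Summing \eqref{pointed} gives the upper bound in Corollary B when $m+n=o(g)$.

For the lower bound, write the ordinary Euler characteristic as a sum over the inertia stack of $\M_g$, as in \cite[\S6]{HZ}. The identity contributes
\[ \pm\chi_g\,(2g-2)(2g-1)\cdots(2g-3+m)\,(2g-2+m)^n . \]
Consider automorphisms of order $d\geq2$ whose quotient has genus $h$ and $j$ branch points. Each has at most $2g+2$ fixed points. Together they contribute at most $(2g+2)^{m+n}$ times
\[ d^{2h+j}\,|\chi^{\mathrm{orb}}(\M_{h,j})|/j!\leq(2d)^{2h+j}(2h)! . \]
We have $d\leq4g+2$, and the Riemann--Hurwitz formula gives $2h\leq g+1$ and $2h+j\leq4g/d+4$. So the nontrivial automorphisms contribute at most $(2g+2)^{m+n}C^gg^g$ in all, and the identity term dominates.

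\subsection{The compactifications}
Fix $l=m+n$. The reduction morphism gives $b(\Mbar_{g,m|n})\leq b(\Mbar_{g,l})$. We bound the latter by summing over stable graphs. Consider a graph with $k$ edges, cycle rank $b_1$, vertices of type $(g_v,n_v)$, and $V_+$ vertices of positive genus. As in Lemma \ref{loops}, $b_1+V_+\geq(k-l)/3$. Fix $\delta>0$, and then a small $\eta>0$.

First suppose $k\geq\eta g$. For $j\geq1$, the ribbon graph complex shows that $H^*(\M_{h,j})$ is generated as an $S_j$-module by at most $C^{h+j}(h+1)^{2h}$ homogeneous elements. Indeed, the spine count bounds the number of unlabelled ribbon graphs by this quantity. So the total Betti number of these strata is at most the number of isomorphism classes of stable graphs with an ordering of the half-edges and a choice of generator at each vertex. For given $b_1$ and $V_+$, that number is at most
\[ C_l^g\,g^{b_1}\,g^{2(g-b_1)-V_+}\leq C_l^g\,g^{2g-(\eta g-l)/3}. \]
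These strata contribute $o(\chi_g)$.

Now suppose $k<\eta g$. Put $a_v=2g_v-2+n_v$ and $a=\sum a_v=2g-2+l$. By \eqref{pointed}, and by the ribbon graph bound when $g_v\leq1$,
\[ b(\M_{g_v,n_v})\leq C_\delta^{\,n_v+1}e^{2\delta g_v}(a_v/2\pi e)^{a_v}. \]
For small $\eta$ and large $g$, the stratum thus contributes at most $e^{3\delta g}\chi_g\prod_v(a_v/a)^{a_v}$.

Choose a plane spanning tree, and direct each remaining edge towards an end with the larger value of $a_v$. There are at most $e^{\delta g}$ choices for the tree, the legs, the pairs $(g_v,n_v)$ and the out-degrees. The graph is then determined by the sequence of heads $w_1,\dots,w_{b_1}$. A vertex has at most $2a_v$ half-edges on edges outside the tree, so
\[ \prod_v(a_v/a)^{a_v}\leq\prod_i(a_{w_i}/a). \]
The right side sums to $1$ over all sequences. These strata therefore contribute at most $e^{4\delta g}\chi_g$, which completes the proof of Corollary B.

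\medskip
Our method loses a subexponential factor twice: in the comparison of metrics \eqref{distortion}, and in the overlap count of Proposition \ref{rigid}. We end by asking what is true at a finer scale.

\begin{quest}\label{question}
Does $b(\M_g)/\chi_g$ tend to $1$? Does $b(\Mbar_g)/\chi_g$ have a positive limit?
\end{quest}

\end{document}
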